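\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\Bt}{\widetilde{B}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
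\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Rank two $p$-curvature conjecture on transcendental curves]{The rank two $p$-curvature conjecture\\on transcendental curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rank two connection with vanishing $p$-curvatures on a complex curve has finite monodromy, unless it is projectively pulled back from an orbicurve over a number field. The main step is that every family of such connections is isomonodromic. We prove this by treating Frobenius descents as points of small height on a moduli space of vector bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{\unskip}
In this paper we establish the Grothendieck--Katz conjecture in rank two on every complex curve that does not map to a hyperbolic orbicurve defined over a number field. A vector bundle with integrable connection $(V,\nabla)$ on a smooth complex variety has a model over a finitely generated subring of $\C$. We say that it has \emph{vanishing $p$-curvatures} if, for all but finitely many primes $p$, the reduction of this model modulo $p$ is generated by its local horizontal sections.

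\begin{conjecture}[Grothendieck--Katz]\label{conj}
A connection with vanishing $p$-curvatures has finite monodromy.
\end{conjecture}

By an \emph{orbicurve} we mean a smooth projective curve $O$ with integer weights $m_P\geq1$ at its points, almost all equal to $1$. It is \emph{hyperbolic} if $K_O^{\rm orb}=K_O+\sum(1-1/m_P)P$ has positive degree. It is \emph{triangular} if $O=\bP^1$ and exactly three weights exceed $1$. A \emph{morphism} from a smooth curve $C$ to $O$ is a nonconstant map whose ramification index at each point of $C$ is divisible by the weight of the image point. It induces a homomorphism from $\pi_1C$ to the orbifold fundamental group of $O$. Our main theorem is the following.

\begin{theorem}\label{main}
Let $C$ be a smooth connected complex curve, not necessarily projective, and let $(V,\nabla)$ be a rank $2$ connection on $C$ with vanishing $p$-curvatures. Then either its monodromy is finite, or its projective monodromy factors through a morphism $C\to O$ to a hyperbolic, non-triangular orbicurve defined over $\Qb$.
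\end{theorem}

Thus any counterexample in rank two is pulled back from a curve over a number field. The conjecture for those curves remains open.

The closest earlier result is due to Patel--Shankar--Whang \cite{PSW}, who built on work of Shankar \cite{Sh}. They prove the rank two conjecture when $C$ is \emph{generic} of genus $g$ with $n$ punctures, that is, when its moduli have the maximal transcendence degree $3g-3+n$. Their proof needs to pinch every simple loop of $C$. Theorem \ref{main} needs no degeneration, and it already applies in transcendence degree one.

Conjecture \ref{conj} is also known for Gauss--Manin connections and hypergeometric equations (Katz \cite{Ka72}), for virtually solvable monodromy (Chudnovsky--Chudnovsky \cite{CC}, Bost \cite{Bost}, Andr\'e \cite{An}), on certain locally symmetric varieties (Farb--Kisin \cite{FK}), and for privileged local systems (Esnault--Groechenig \cite{EG}). Lam--Litt \cite{LL} prove a non-abelian analogue of Katz's theorem.

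\subsection{Isomonodromy}
Conjecture \ref{conj} predicts that the monodromy of a connection with vanishing $p$-curvatures cannot vary in a family. In \cite[Theorem 1.7]{PSW} this is deduced from the open conjecture that all such connections are semisimple. We prove it unconditionally in rank two.

\begin{theorem}\label{iso}
Let $X\to S$ be a smooth projective morphism with connected fibers, where $S$ is a smooth connected variety over $\Qb$. Let $(V,\nabla)$ be a rank $2$ bundle on $X$ with an integrable connection relative to $S$ and vanishing $p$-curvatures. Then the monodromy representation of $(V,\nabla)|_{X_s}$ is locally constant in $s\in S(\C)$, up to conjugation.
\end{theorem}

Isomonodromy lets us extend a connection on $C$ to the total space of a model of $C$ over $\Qb$. Theorem \ref{main} then follows from the classification of rank two local systems by Corlette--Simpson \cite{CS}.

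\subsection{Frobenius descents as small points}
Suppose that the monodromy varies along a family of curves over a curve $B$. We reach a contradiction in four steps.
\begin{enumerate}
\item Modulo $p$, the connection is the Frobenius pullback of a stable bundle $V'_p$. This bundle is an inseparable point of degree $p$ of the relative moduli space $\M\to B$. Its derivative is a \emph{nonzero vertical tangent vector}, and both the point and the vector have height $o(p)$. Letting $p\to\infty$ gives complex subvarieties $Y\subset\M$ and $Z\subset\bP(T_{\M/B})$ (Section \ref{sect:2}).
\item The Narasimhan--Seshadri theorem foliates $\M$ by the curves along which the unitary monodromy is constant. Smallness forces $Y$ to be a union of leaves, and forces the vectors in $Z$ to keep their Hodge type along the leaves. To measure the height of a tangent vector, we encode it as a parabolic bundle of rank four and let the parabolic weight tend to zero (Sections \ref{sect:3} and \ref{sect:4}).
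\item Such vectors are closed holomorphic $\mathfrak{sl}_2$-valued one-forms on the family of curves over a leaf. An ergodic argument shows that these forms have rank one. Integrating them gives a map to a constant curve (Section \ref{sect:5}).
\item The original connection descends to this constant curve. There its traces are holomorphic functions on the complete curve $B$, so they are constant.
\end{enumerate}
The use of a foliation to study small points is modelled on the work of Cantat--Gao--Habegger--Xie \cite{CGHX} for abelian schemes. Derivatives of inseparable points of abelian varieties are used by R\"ossler \cite{Ro}. Step (3) is a version, for leaves that need not be closed, of Simpson's factorization theorem for non-rigid rank two local systems \cite{Si}.

\subsection{Some applications}
Curves that map to an orbicurve as in Theorem \ref{main} are rare. In Section \ref{sect:7} we deduce:

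\begin{corollary}\label{cor}
Let $2g-2+n>0$, and fix a projective embedding over $\Qb$ of the coarse moduli space $M_{g,n}$. There is an integer $D$ such that Conjecture \ref{conj} holds in rank $2$ on every curve $C$ of genus $g$ with $n$ punctures that satisfies one of the following conditions.
\begin{enumerate}
\item The moduli point of $C$ has transcendence degree at least $2g-2+n$.
\item The moduli point of $C$ lies on no proper hypersurface section of $M_{g,n}$ that is defined over $\Qb$ and has degree at most $D$.
\end{enumerate}
\end{corollary}

Part (1) covers the generic hyperelliptic curve of each genus, and the generic curve of each gonality. Part (2) contains the main theorem of \cite{PSW}, whose hypothesis is (2) with $D=\infty$. It also gives curves with a single transcendental parameter in every $M_{g,n}$ of positive dimension. An example is $\bP^1\setminus\{0,1,\infty,t,t^N,\dots,t^{N^{n-4}}\}$, for $t$ transcendental and $N$ large in terms of $n$.

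\section{Frobenius descent in families}\label{sect:2}

In this section we state the one-parameter case of Theorem \ref{iso}, and carry out the part of its proof that takes place in characteristic $p$.

\subsection{The deformation class}\label{sect:kappa}
Let $B$ be a smooth projective curve over $\Qb$ with function field $K$, and let $\partial$ be a nonzero derivation of $K$ over $\Qb$. Let $X_K$ be a smooth projective geometrically connected curve, and let $(V,\nabla)$ be an $\SL_2$-connection on $X_K$ relative to $K$. Put $W=\ad V=\End^0V$.

Locally on $X_K$, lift $\nabla$ to $\SL_2$-connections $\nabla_i$ relative to $\Qb$. Contract the differences $\nabla_i-\nabla_j$ and the curvatures $\nabla_i^2$ with $\partial$. The result is a \v Cech--de Rham cocycle, whose class
\[
\kappa\in H^1_{\rm dR}(X_K,W)
\]
is independent of the lifts. It is the obstruction to extending $\nabla$ to an integrable connection relative to $\Qb$. Over $\C$ it is the derivative of the monodromy.

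\begin{theorem}\label{onepar}
If $(V,\nabla)$ has vanishing $p$-curvatures and Zariski dense monodromy in $\SL_2$, then $\kappa=0$.
\end{theorem}

\emph{Until the end of Section \ref{sect:5} we assume these hypotheses, and we suppose that $\kappa\neq0$.} The genus $g$ of $X_K$ is then at least $2$. We are free to replace $K$ by a finite extension and $X_K$ by a finite \'etale cover. Since $W$ is self-dual, $\kappa$ defines an extension of connections
\[
0\to\Oo\to E\to W\to0 .
\]

For each large prime $p$, choose a place of $\Qb$ above $p$. Denote its residue field by $k_p$, and the reductions of $B$ and $K$ by $B_p$ and $K_p$. Put $K_p'=K_p^{1/p}$, and let $B_p'\to B_p$ be the corresponding cover of degree $p$. The $p$-th power map identifies $K'_p$ with $K_p$. Under this identification, $\partial$ becomes a derivation $\delta$ of $K_p'$ that kills the subfield $K_p$, and the relative Frobenius becomes a morphism $\Phi:X_{K_p}\to X_{K_p'}$.

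By Cartier descent \cite[Theorem 5.1]{Ka70}, the reduction of $(V,\nabla)$ is $\Phi^*V_p'$ with its canonical connection. Here $V'_p$ is a bundle with trivial determinant on $X_{K'_p}$. Put $W'_p=\ad V'_p$. If $g_{ij}$ are transition matrices of $V_p'$, then $g_{ij}^{-1}\delta g_{ij}$ defines its Kodaira--Spencer class
\[
\xi_p\in H^1(X_{K'_p},W_p').
\]

\begin{lemma}\label{descent}
For large $p$, the bundles $V'_p$ and $W_p'$ are geometrically stable, and $\xi_p\neq0$. The reduction of $E$ is the pullback by $\Phi$ of the extension of $W_p'$ by $\Oo$ with class $\xi_p$. In particular, $E$ has vanishing $p$-curvatures.
\end{lemma}

\begin{proof}
A subbundle of $V_p'$ or $W'_p$ of nonnegative degree pulls back to a horizontal subbundle of $V$ or $W$ of nonnegative degree. Such subbundles are parametrized by a scheme of finite type. If proper nonzero ones existed for infinitely many $p$, one would exist over $\overline K$, contrary to Zariski density.

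To compute $\kappa$ modulo $p$, take for $\nabla_i$ the trivial connections attached to local frames of $V_p'$. They are flat, and their differences give the cocycle $g_{ij}^{-1}\delta g_{ij}$. So $\kappa$ is the image of $\xi_p$ under the map $H^1(W'_p)\to H^1_{\rm dR}(W)$, which is pullback of extensions by $\Phi$. Finally, $\kappa$ is nonzero modulo large $p$.
\end{proof}

\subsection{Good reduction}
After extending $K$, we may assume that the minimal regular model $\pi:X\to B$ is semistable and has a section $x$. Put $\omega=\omega_{X/B}$ and $\psi=-x^2\geq 0$. Let $B^\circ\subset B$ be a hyperbolic Zariski open subset over which $\pi$ is smooth.

We use the good reduction theorem of \cite[Theorem 1.5]{PSW}. It says that, on a smooth family of irreducible curves over a number field, not necessarily proper, a relative connection with vanishing $p$-curvatures extends across any fiber in codimension one.

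At a node of a fiber, $\pi$ has the form $t=uv$, and $D=u\partial_u-v\partial_v$ generates $\omega^{-1}$. For a connection with values in $\omega$, the \emph{residue} is the endomorphism that $\nabla_D$ induces on the fiber at the node.

\begin{lemma}\label{residues}
After passing to a finite \'etale cover of $X_K$ and a finite extension of $K$, the connection $E$ extends to a vector bundle on $X$ with a connection $E\to E\otimes\omega$ whose residues have integer eigenvalues.
\end{lemma}

\begin{proof}
Good reduction extends $E$ over the generic point of every component of every fiber. The reflexive extension to the regular surface $X$ is locally free, and the connection extends by Hartogs' theorem. Since $D^p\equiv D$, each residue $R$ satisfies $R^p\equiv R$ modulo almost all primes. By Chebotarev's theorem its eigenvalues are rational. Let $N_0$ be a common denominator for all the nodes.

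As $t\to0$, the eigenvalues of the monodromy along the vanishing cycle $|u|=|v|$ tend to those of $\exp(-2\pi iR)$. Surface groups are residually $\ell$-groups for every prime $\ell$. So there is a finite characteristic cover of the fiber on which all vanishing cycles lift with degree divisible by $N_0$. The vanishing cycles of the minimal semistable model of this cover are the lifts of the old ones. Their limiting eigenvalues equal $1$, so the residues of any extension to this model have integer eigenvalues.
\end{proof}

We fix such an extension, and denote it again by $E$.

\subsection{Heights}
Let $T\to B$ be a map from a smooth projective curve, in any characteristic, whose image meets $B^\circ$. Let $G$ be a torsion-free sheaf on $X_T$, of rank $4$ and of degree $0$ on the generic fiber. Write $\lambda(G)=\deg\det R\pi_*G$, and put
\begin{align*}
\theta(G)&=\tfrac12\bigl(4\lambda(\Oo)+4\lambda(\omega)-\lambda(G)-\lambda(G\otimes\omega)\bigr),\\
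\deg G|_x&=\lambda(G)-\lambda(G(-x)).
\end{align*}
Given a quotient line bundle $N$ of $G|_x$, and $\tau=1/m$ with $m>4$ an integer, define
\[
h_\tau(G,N)=\theta(G)+\tau\,(4\deg N-\deg G|_x)+6\tau^2\psi\deg(T/B).
\]

The surface $X_T$ has singularities of type $A$, none of them on $x$. Let $\sigma$ be its minimal resolution. By \cite[Lemma 1.1]{AV}, the sheaf $\widetilde G=\sigma^*(G^{\vee\vee})/\text{torsion}$ is locally free, and $R\sigma_*\widetilde G=G^{\vee\vee}$. Riemann--Roch therefore gives
\begin{equation}\label{RR}
\theta(G)=-\ch_2(\widetilde G)+\operatorname{length}(G^{\vee\vee}/G).
\end{equation}

Let $X'_p=X_p\times_{B_p}B_p'$. The sheaf $E'_p$ of horizontal sections of $E$ modulo $p$ is a reflexive sheaf on $X_p'$. The map $\Phi^*E_p'\to E$ is an isomorphism away from the nodes. In particular $E'_p|_x$ is identified with the reduction of the fixed bundle $E|_x$.

\begin{proposition}\label{small}
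As $p\to\infty$, we have $\theta(E_p')=O(1)$, and $\lambda(E'_p\otimes A)=O(p)$ for each line bundle $A$ on $X$. Moreover, there is a vector bundle on $X$ whose pullback to $X'_p$ surjects onto $E'_p$ for all large $p$.
\end{proposition}

\begin{proof}
At a node, $\Phi$ is given by the inclusion $k_p[[u^p,v^p,uv]]\subset k_p[[u,v]]$. Since $\nabla_D^p=\nabla_D$, the completion of $E$ has a basis of eigenvectors $e_i$ of $\nabla_D$. The eigenvalues are the reductions of the integers $a_i$ of Lemma \ref{residues}. Hence $E'_p$ is formally a sum of modules of rank one. If $a_i\ge0$, the $i$-th summand is generated by $v^{a_i}e_i$ and $u^{p-a_i}e_i$. If $a_i<0$, the same holds with $u,v$ exchanged and $|a_i|$ in place of $a_i$.

Blow up $X_p$ above the nodes until $\Phi$ lifts to the resolution of $X'_p$. The pullback of $\widetilde{E_p'}$ is the subsheaf of the pullback of $E$ generated by $E'_p$. Above a node it equals $\bigoplus\Oo(-D_i)e_i$, where $D_i$ is exceptional and $-D_i^2$ is the multiplicity $|a_i|(p-|a_i|)$ of the corresponding ideal. Summing over all nodes gives
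\[
p\ch_2(\widetilde{E_p'})=\ch_2(E)-\tfrac12\sum|a_i|(p-|a_i|).
\]
So $\theta(E_p')=O(1)$. The pullback of $A$ to $X'_p$ becomes $A^{\otimes p}$ under $\Phi^*$, which gives $c_1(\widetilde{E'_p})\cdot A=c_1(E)\cdot A$. The second estimate now follows from Riemann--Roch.

Fix a very ample $\Oo(1)$ on $X$. Suppose that $E_p'(l)$ has nonzero $H^1$ on some fiber. By duality, $E'_p$ maps nontrivially to $\omega(-l)$ on that fiber. Pull this map back by $\Phi$, and use the generators above. On the normalization of some component of a fiber of $X_p$, we obtain a nonzero map
\[
E(-p\cdot\text{nodes})\to\omega^p(-pl).
\]
This is impossible once $l$ exceeds a bound independent of $p$. By Castelnuovo--Mumford regularity, for one fixed $l$ the vector bundle $G_p=\pi_*E'_p(l)$ generates $E_p'(l)$ for all large $p$.

The degree of $G_p$ is $O(p)$. A line subbundle $L\subset G_p$ gives a nonzero map $\pi^*L\to E(pl)$, so its degree is bounded above by $O(p)$. Hence all the slopes of $G_p$ are $O(p)$. The genus of $B'_p$ is constant. So, after a twist by the pullback of a fixed line bundle on $B$, the bundle $G_p$ is generated by $\operatorname{rk}G_p+1$ sections.
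\end{proof}

\subsection{Passage to characteristic zero}\label{sect:limit}
Fix a nonprincipal ultrafilter on the set of primes. The ultraproduct of the $k_p$ is algebraically closed, contains $\Qb$, and has the cardinality of the continuum. We identify it with $\C$. The ultraproduct $\K$ of the $K'_p$ contains $\C(B)$, and it has a derivation $\delta$ that kills $\C(B)$. By \L o\'s's theorem, a finite system of equations and inequations holds over $\K$ if and only if it holds over $K'_p$ for \emph{most} $p$, meaning a set of primes in the ultrafilter.

Let $\M\to B^\circ$ be the moduli space of rank $2$ bundles with trivial determinant that are stable and have stable adjoint bundle. The $V_p'$ define a point $y\in\M(\K)$, and the $\xi_p$ define the nonzero vertical tangent vector $\delta y$. Let
\[
Y\subset\M_\C,\qquad Z\subset\bP(T_{\M/B^\circ})_\C
\]
be the Zariski closures over $\C$ of $y$ and of the line spanned by $\delta y$. They are irreducible, $Z$ dominates $Y$, and $Y$ dominates $B^\circ$. Since $\delta$ is $\C$-linear, \emph{a general point of $Z$ is a line tangent to a fiber of $Y$}. In particular
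\[
d=\dim Y-1\geq1 .
\]

Let $\N\to B^\circ$ be the moduli space of pairs $(G,H)$ of the following kind. The bundle $G$ is semistable of rank $4$ with trivial determinant, and $H\subset G_x$ is a hyperplane that contains the fiber of no nonzero subbundle of degree $0$. For every $0<\tau<1/4$, these are the stable parabolic bundles with weight $\tau$ on $H$ and weight $-3\tau$ on $N=G_x/H$, and there are no strictly semistable ones. So $\N$ is smooth and projective over $B^\circ$. It has a universal family, because $N$ rigidifies the scalars.

A point $(V_0,\C\xi)$ of $Z$ defines a nonsplit extension $G$ of $\ad V_0$ by $\Oo$. Its only proper nonzero subbundle of degree $0$ is $\Oo$. So $(G,H)\in\N$ whenever $H\not\supset\Oo_x$. Let $\Zh\subset\N_\C$ be the closure of the set of all these pairs. The automorphisms of $G$ are scalar, and $G$ determines the point of $Z$ up to finitely many choices. Hence
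\[
e=\dim\Zh=\dim Z+3 .
\]

We next choose hyperplanes in characteristic $p$. Take a nonconstant $t\in K$, and view its reduction in $K'_p\cong K_p$. The elements $(t^{\lfloor\log p\rfloor^i})_p$ of $\K$, for $i\geq1$, are algebraically independent over $\C$. Three of them remain independent over any given finitely generated extension of $\C$ in $\K$. Fix a rational frame of $E|_x$ adapted to $\Oo\subset E$, and use three such elements as the affine coordinates of hyperplanes $H_p\subset E'_p|_x$. With a suitable choice:
\begin{itemize}
\item the pairs $(E_p',H_p)$ define a point of $\N(\K)$ with Zariski closure $\Zh$; and
\item the quotient line bundles $N_p$ of $E'_p|_x$ have degree $o(p)$.
\end{itemize}
By Proposition \ref{small}, for each fixed $\tau$ we have
\begin{equation}\label{hsmall}
h_\tau(E_p',N_p)=6\psi\tau^2p+o(p).
\end{equation}

\section{A height inequality}\label{sect:3}

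The aim of this section is to turn \eqref{hsmall} into a bound for the volume of $\Zh$. From now on, varieties are over $\C$ unless we say otherwise.

\subsection{Betti forms}
Let $\Sigma$ be the oriented surface underlying a smooth fiber of $X$. Let $\mathfrak X$ be the manifold of conjugacy classes of representations $\rho:\pi_1\Sigma\to\SU(2)$ whose adjoint representation $\ad\rho$ on $\mathfrak{sl}_2(\C)$ is irreducible. It carries the symplectic form
\[
\varpi(a,a')=-\frac1{4\pi^2}\int_\Sigma\tr(a\wedge a')
\]
of Atiyah--Bott and Goldman \cite{Go}. Let $\Bt$ be the universal cover of $B^\circ$. The Narasimhan--Seshadri theorem gives a real analytic isomorphism $\M\times_{B^\circ}\Bt\cong\mathfrak X\times\Bt$. The curves $\{\rho\}\times\Bt$ are holomorphic, and we call their images in $\M$ the \emph{Betti leaves}. The form $\varpi$ defines a closed form $\Omega$ on $\M$, whose kernel is the tangent bundle of the leaves.

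Similarly, by Mehta--Seshadri \cite{MS}, each weight $\tau$ identifies the fibers of $\N$ with a space of representations $\pi_1(\Sigma\setminus x)\to\SU(4)$ with fixed local monodromy. The symplectic form of that space defines a smooth closed form $\Omega_\tau$ on $\N$.

We need the Chern--Weil description of this form when $\tau=1/m$. Consider a family $(G,H)$ over a base $T$, and a finite cover $q:\widehat X\to X_T$ with $q^*x=m\hat x$. Let $w$ be a local equation of $\hat x$, and let $e_1,\dots,e_4$ be a local frame of $G$ whose first three members span $H$ along $x$. Let $\widehat G$ be the modification of $q^*G$ spanned by $w^{-1}e_1,w^{-1}e_2,w^{-1}e_3,w^3e_4$. Then $c_1(\widehat G)=q^*c_1(G)$, and
\begin{equation}\label{ch2}
-\ch_2(\widehat G)=-q^*\ch_2(G)+\hat x\cdot q^*\bigl(4c_1(N)-c_1(G)\bigr)-6\hat x^2 .
\end{equation}

Where $\widehat X$ is smooth over $T$, the unitary representations give a smooth metric on $\widehat G$ that is flat on the fibers. Let $R$ be the trace-free part of its curvature. Contract $R$ with a lift of a tangent vector $v$ of $T$, and restrict to the fiber. The result represents the derivative of the monodromy along $v$, and it has type $(0,1)$ if $v$ has type $(1,0)$. Hence
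\begin{equation}\label{CW}
\Omega_\tau=\frac1{8\pi^2\deg q}\,\pi_*\tr(R\wedge R),
\end{equation}
and $\Omega_\tau$ is a semipositive $(1,1)$-form. The same argument applies to $\Omega$.

Formulas \eqref{ch2} and \eqref{CW} show that $\Omega_\tau$ represents a rational divisor class on a Zariski open subset of $\N$. They also show that its class on a fiber $\N_b$ is $\Theta+\tau\Theta'$, where $\Theta$ and $\Theta'$ do not depend on $\tau$. Here $\Theta=-\pi_*\ch_2(G)$ is the pullback of the theta class from the moduli space of semistable bundles of rank $4$ \cite{DN}. For general $b$, the image of $\Zh_b$ in that space has dimension $d$. So $\Theta^{d+1}$ vanishes on $\Zh_b$, and
\begin{equation}\label{fibervol}
\int_{\Zh_b}\Omega_\tau^{e-1}=O(\tau^{e-1-d})\qquad(\tau\to0).
\end{equation}

\subsection{The inequality for curves}
The next lemma is a quantitative form of the relative Bogomolov inequality; compare Moriwaki \cite{Mo}.

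\begin{lemma}\label{curvebound}
Let $T$, $G$ and $N$ be as in the definition of $h_\tau$, and suppose that they define a map $T^\circ\to\N$ on a dense Zariski open subset of $T$. Then
\[
\int_{T^\circ}\Omega_\tau\leq h_\tau(G,N).
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the length of $G^{\vee\vee}/G$. Passing to $G^{\vee\vee}$ lowers $\theta$ by $\ell$, preserves $\deg G|_x$, and raises $\deg N$ by at most $\ell$. Since $4\tau<1$, it does not increase $h_\tau$. By \eqref{RR}, we may therefore work with the vector bundle $\widetilde G$ on the resolution of $X_T$.

Kawamata's covering lemma \cite[Proposition 4.1.12]{La} gives a finite cover $q$ of this surface, with $\widehat X$ smooth and projective and $q^*x=m\hat x$. Shrink $T^\circ$ so that $\widehat X$ is smooth over it. By \eqref{ch2}, we have $-\ch_2(\widehat G)=h_\tau\deg q$. The Hodge index theorem gives $c_1(\widehat G)^2\leq0$.

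Choose a smooth metric $h_0$ on $\widehat G$ over all of $\widehat X$. Let $\Omega^0$ be the form \eqref{CW} computed from $h_0$. It is integrable on $T^\circ$, and
\[
\int_{T^\circ}\Omega^0=\frac{-\ch_2(\widehat G)+c_1(\widehat G)^2/8}{\deg q}\leq h_\tau .
\]
Rescale the fiberwise flat metric by a function, to get a metric $h$ with $\det h=\det h_0$. This does not change $R$. By the Bott--Chern formula, $\Omega_\tau-\Omega^0=dd^cu$, where $u(t)$ is a positive multiple of Donaldson's functional of $h$ relative to $h_0$ on the fiber over $t$. Among metrics with given determinant, a projectively flat metric minimizes this functional \cite{Do}. Hence $u\leq0$.

Let $\bar u(r)$ be the mean of $u$ on the circle of radius $r$ about a point of $T\setminus T^\circ$. Since $dd^cu\geq-\Omega^0$, the quantity $r\bar u'(r)$ has a limit in $[-\infty,\infty)$ as $r\to0$. The limit is nonnegative because $\bar u$ is bounded above. Stokes' theorem now gives $\int_{T^\circ}dd^cu\leq0$.
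\end{proof}

\subsection{The inequality for $\Zh$}
The following is an analogue of Zhang's inequality between the height of a variety and the heights of its generic points \cite{Zh}.

\begin{proposition}\label{volume}
As $\tau=1/m\to0$, we have $\int_{\Zh}\Omega_\tau^e=O(\tau^{e+1-d})$.
\end{proposition}

\begin{proof}
Fix $\tau$ and a rational number $c>6\psi\tau^2$. By \eqref{fibervol}, it suffices to prove that
\begin{equation}\label{zhang}
\int_{\Zh}\Omega_\tau^e\leq ec\int_{\Zh_b}\Omega_\tau^{e-1}
\end{equation}
for general $b$.

Let $Q\to B$ be the projective scheme that parametrizes quotients $G$, with the Hilbert polynomial of $\Oo^4$, of the bundle in Proposition \ref{small}, together with a quotient line of $G_x$. It has a model over a ring of $S$-integers. The function $h_\tau$ is the degree of a $\Q$-line bundle $L_\tau$ on $Q$. The pairs $(E'_p,N_p)$ define maps from $B_p'$ to the reductions of $Q$. There is an ample class $A$ on $Q$ made from a determinant of cohomology, the quotient line, and the class $F$ of a fiber over $B$. Its degree on $B_p'$ is $O(p)$.

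Let $Q_0\subset Q_\C$ be the closure of the resulting $\K$-point. It has a dominant rational map to $\Zh$. We claim that $L_\tau-cF$ is not pseudoeffective on $Q_0$. Otherwise, for each rational $\epsilon>0$, a multiple of $L_\tau-cF+\epsilon A$ has a nonzero section on $Q_0$. For most $p$, this gives a section that is not identically zero on $B_p'$. Then
\[
h_\tau(E'_p,N_p)-cp+\epsilon\,O(p)\geq0,
\]
which contradicts \eqref{hsmall} when $\epsilon$ is small.

By \cite[Theorem 0.2]{BDPP}, $Q_0$ has a covering family of irreducible curves $T$ with $L_\tau\cdot T<cF\cdot T$. Lemma \ref{curvebound} gives $L_\tau\cdot T\geq0$, so these curves dominate $B$. Their images therefore form a covering family of curves on $\Zh$. Cutting down the parameter space and resolving, we obtain a smooth projective variety $I$ of dimension $e$ with a map $I\to Q_0$, such that:
\begin{itemize}
\item $I$ is fibered by curves $T$ with $L_\tau\cdot T<cF\cdot T$; and
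\item the part $I^\circ$ of $I$ over $B^\circ$ has a generically finite morphism onto $\Zh$.
\end{itemize}

Apply Lemma \ref{curvebound} to the general linear curve sections of $I$ in a projective embedding. By Crofton's formula, $\Omega_\tau$ has finite mass on $I^\circ$. By the Skoda--El Mir theorem, its extension by zero is a closed positive current on $I$. The class $\alpha$ of this current is a real divisor class, since this is true on a Zariski open subset. Integrating over the space of fibers $T$ and using Lemma \ref{curvebound} again, we get $\alpha\cdot T\le L_\tau\cdot T$. Hence $\vol(\alpha-cF)=0$.

By Boucksom \cite{Bou}, the volume of a class is at least $\int S_{\rm ac}^e$ for every closed positive current $S$ in it. A general fiber $I_b$ has trivial normal bundle, and $\alpha|_{I_b}$ is represented by the smooth semipositive form $\Omega_\tau$. The restriction sequences to $I_b$ and the continuity of the volume therefore give
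\[
\int_{I^\circ}\Omega_\tau^e\leq\vol(\alpha)\leq\vol(\alpha-cF)+ec\vol(\alpha|_{I_b})=ec\int_{I_b}\Omega_\tau^{e-1}.
\]
Dividing by the degree of $I^\circ\to\Zh$ gives \eqref{zhang}.
\end{proof}

\begin{remark}\label{finitevol}
The same argument shows that every subvariety of a fiber $\M_b$ has finite $\Omega$-volume. Choose a smooth projective variety that is generically finite over it and maps to a Quot scheme of $X_b$. The proof of Lemma \ref{curvebound}, without the parabolic structure, bounds the mass of $\Omega$ there. Boucksom's inequality then bounds its top power.
\end{remark}

\section{Flat tangent vectors}\label{sect:4}

For $\rho\in\mathfrak X$, put $\mathsf H_\rho=H^1(\Sigma,\ad\rho)=T_\rho\mathfrak X\otimes\C$. Each $b\in\Bt$ gives a Hodge decomposition $\mathsf H_\rho=H^{1,0}_b\oplus H_b^{0,1}$. The first summand varies holomorphically with $b$, and the second is the holomorphic tangent space of $\M_b$. The Hermitian intersection form $h$ on $\mathsf H_\rho$ does not depend on $b$. The two summands are orthogonal for $h$, and we normalize it to be $\|\cdot\|^2$ on $H^{0,1}_b$ and $-\|\cdot\|^2$ on $H_b^{1,0}$.

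We devote this section to the following statement.

\begin{proposition}\label{flat}
The variety $Y$ is a union of Betti leaves, so it corresponds to a closed subset $\Y\subset\mathfrak X$ invariant under $\pi_1B^\circ$. For all $\rho$ in a nonempty open subset of the smooth locus of $\Y$, the space
\[
\U_\rho=(T_\rho\Y\otimes\C)\cap\bigcap_{b\in\Bt}H_b^{1,0}
\]
is nonzero.
\end{proposition}

We will compute $\Omega_\tau$ to leading order on a piece of $\Zh$, and compare the result with Proposition \ref{volume}.

\subsection{Small weights}
Let $U$ be a small ball in the smooth locus of $Z$. We choose it so that its points are lines tangent to $Y$, the maps $U\to Y\to B^\circ$ are submersions, and the pullback of $\Omega$ has constant rank. We will shrink $U$ freely.

A point $z\in U$ gives a point $b(z)$, a bundle $V_z$ with representation $\rho_z$, and a line in $H^1(\ad V_z)$. Choose a holomorphically varying generator $\xi_z$ of this line, which we identify with its harmonic representative. Choose $\rho_z$ to depend smoothly on its conjugacy class alone.

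Let $G_{z,\epsilon}$ be the extension of $\ad V_z$ by $\Oo$ with class $\epsilon\xi_z$. Using cocycles supported away from $x$, we identify its fiber at $x$ with $\C\oplus\C^3$, compatibly with the determinant. Let $H_\varphi$ be the graph of a linear form $\varphi:\C^3\to\C$. For $\epsilon\neq0$, the pair
\begin{equation}\label{rescale}
(G_{z,\epsilon},H_\varphi)\cong(G_{z,1},H_{\varphi/\epsilon})
\end{equation}
is a point of $\Zh$.

Let $\mathfrak R\subset\Hom(\pi_1(\Sigma\setminus x),\SU(4))=\SU(4)^{2g}$ be the open set where the local monodromy is $\exp(-2\pi i\mu)$, with $\mu$ a small trace-free Hermitian matrix. For a hyperplane $P\subset\C^4$, let $\Gamma_P$ act as $1$ on $P$ and as $-3$ on $P^\perp$. Put $\Gamma_0=\Gamma_{H_0}$ and
\[
r_z=1\oplus\ad\rho_z,\qquad a_z=\begin{pmatrix}0&\xi_z\\-\xi_z^*&0\end{pmatrix}\in H^1(\Sigma,\mathfrak{su}_4),
\]
where $\pi_1\Sigma$ acts on $\mathfrak{su}_4$ through $r_z$.

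\begin{lemma}\label{IFT}
For $z\in U$ and for small $\varphi$ and $\epsilon\in\R$, there are $r\in\mathfrak R$, a hyperplane $P$, and a number $t>0$, depending smoothly on $(z,\varphi,\epsilon)$, with the following properties.
\begin{enumerate}
\item We have $\mu(r)=\epsilon^2t\,\Gamma_P$. For $\epsilon\neq0$, the parabolic bundle of $r$ on $X_{b(z)}$ is $(G_{z,\epsilon},H_\varphi)$.
\item At $\epsilon=0$ we have $r=r_z$, and $\partial r/\partial\epsilon$ is a cocycle with class $a_z$.
\item At $\epsilon=0$ we have $P=\gamma_z^{-1}H_\varphi$ for a block diagonal matrix $\gamma_z$, and $t=c_0\|\xi_z\|^2/\tr(\Gamma_0\Gamma_P)$ for a constant $c_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(b,r)$ be the Deligne extension of $r$ to $X_b$ with residue $\mu(r)$. A local coordinate along $x$ identifies its fiber at $x$ with $\C^4$. We seek $(r,\gamma,\tau)\in\mathfrak R\times\SL_4(\C)\times\R$ such that:
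\begin{itemize}
\item[(i)] there is an isomorphism $G(b(z),r)\to G_{z,\epsilon}$ inducing $\gamma$ at $x$; and
\item[(ii)] $\mu(r)=\tau\Gamma_P$, where $P=\gamma^{-1}H_\varphi$.
\end{itemize}
Semistable bundles with trivial determinant and a frame at $x$ are unobstructed and have no automorphisms. So (i) is an equation in a manifold with tangent space $H^1(\End^0G(-x))$, and the quotient of this space by the variations of $\gamma$ is $H^1(\End^0G)$. For $\epsilon=0$ we have the solutions $(r_z,\gamma_z,0)$, where $\gamma_z$ compares the two frames.

We check that the linearization of the system is surjective at these solutions. By \cite{Go}, the image of $d\mu$ is the orthogonal complement of the centralizer of $r_z$, which is $\Gamma_0^\perp$. Since $\tr(\Gamma_0\Gamma_P)>0$, the linearization of (ii) is surjective. The kernel of $d\mu$ is the space of cocycles $Z^1(\pi_1\Sigma,\mathfrak{su}_4)$. By Hodge theory it maps onto $H^1(\End^0G)$, by taking $(0,1)$-parts. This proves surjectivity. By the implicit function theorem, the solutions extend smoothly to small $\epsilon$.

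Differentiate (ii) at $\epsilon=0$ and pair with $\Gamma_0$. We find that $\partial\tau/\partial\epsilon=0$, so $\partial r/\partial\epsilon$ is a cocycle. By (i) its $(0,1)$-part is $\xi_z$, so its class is $a_z$. The function $\tr(\Gamma_0\mu)$ is critical at $r_z$, and its Hessian on cocycles is given by the cup product \cite{Go}:
\[
\tr(\Gamma_0\mu(r))=\frac{\epsilon^2}{2\pi i}\int_\Sigma\tr(\Gamma_0\,a_z\wedge a_z)+O(\epsilon^3)=\frac{2\epsilon^2}{\pi i}\int_\Sigma\xi_z\wedge\xi_z^*+O(\epsilon^3).
\]
The leading term is a positive multiple of $\epsilon^2\|\xi_z\|^2$. So we may take $t=\tau/\epsilon^2$.
\end{proof}

\subsection{Proof of Proposition \ref{flat}}
The equation $\epsilon^2t=\tau$ has a solution $\epsilon=\sqrt\tau\,s(z,\varphi,\sqrt\tau)$ with $s$ smooth and positive. Substituting it in \eqref{rescale} gives maps $j_\tau:U\times\Delta\to\Zh$, where $\Delta$ is a small ball of forms $\varphi$. These maps have fibers of bounded cardinality, because $\varphi\mapsto\varphi/s$ is injective on $\Delta$.

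By Jeffrey \cite{Je}, there is a closed invariant $2$-form $\varpi$ on $\mathfrak R$ with moment map a multiple of $\mu$. At points of $\mu^{-1}(0)$ it restricts on cocycles to the cup product form. Its reductions at small coadjoint orbits are the parabolic moduli spaces with their symplectic forms. Hence
\[
j_\tau^*\Omega_\tau=r^*\varpi+\tau P^*\omega_0,
\]
where $\omega_0$ is an invariant symplectic form on the space of hyperplanes.

Let $\mathcal K\subset T(U\times\Delta)$ be the kernel of the pullback of $\Omega$. Since $\Omega$ is semipositive, $\mathcal K$ is also the kernel of the differential of $\rho_z$. Its complex corank $d'$ is $d$ or $d+1$.

In local coordinates on $\mathfrak R$ we have $r=r_z+\sqrt\tau\,s\,\partial_\epsilon r+O(\tau)$, and this expansion can be differentiated in $(z,\varphi)$. For $v\in\mathcal K$, the leading term of $dr(v)$ is thus $\sqrt\tau$ times a cocycle with class $\partial_v(sa_z)$. This class is off-diagonal, so it is orthogonal to the derivatives of $r_z$. We obtain three estimates:
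\begin{itemize}
\item $j_\tau^*\Omega_\tau=4\Omega+O(\sqrt\tau)$;
\item $j_\tau^*\Omega_\tau(v,\cdot)=O(\tau)$ for $v\in\mathcal K$;
\item $j_\tau^*\Omega_\tau|_{\mathcal K}=\tau\Omega'+O(\tau^{3/2})$, where $\Omega'=(sa_z)^*\varpi+P^*\omega_0$, evaluated at $\tau=0$.
\end{itemize}
Suppose that $\Omega'$ is nondegenerate on $\mathcal K$ at some point. Then $\tau^{d'-e}(j_\tau^*\Omega_\tau)^e$ converges to a volume form near that point. Since $\Omega_\tau^e\geq0$ on all of $\Zh$, we get
\[
\int_{\Zh}\Omega_\tau^e\gg\tau^{e-d'}\geq\tau^{e-d}.
\]
This contradicts Proposition \ref{volume}. So $\Omega'$ is degenerate everywhere.

We compute $\Omega'$ at $\varphi=0$. There $P=H_0$ for all $z$, the function $s$ is a constant multiple of $1/\|\xi_z\|$, and $\partial s/\partial\varphi=0$. So $\Omega'$ is the direct sum of a nondegenerate form in $\varphi$ and a multiple of the form $\eta=(a_z/\|\xi_z\|)^*\varpi$ on $\mathcal K\cap TU$. Therefore $\eta$ is degenerate everywhere.

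Restrict to a complex submanifold of $U$ on which $\rho_z=\rho$ is constant, and view $\xi=\xi_z$ as a map to $\mathsf H_\rho$. It takes values in $H^{0,1}$, which varies antiholomorphically, and it is holomorphic modulo $H^{1,0}$. So $\partial_v\xi\in H^{0,1}$ and $\partial_{\bar v}\xi\in H^{1,0}$ for $v$ of type $(1,0)$. On off-diagonal classes, $\varpi$ is a multiple of $\operatorname{Im}h$. Hence $\eta$ is a nonzero multiple of $i\partial\bar\partial\log h(\xi,\xi)$, and
\[
\partial_v\partial_{\bar v}\log h(\xi,\xi)=\frac{\|\partial_v\xi\bmod\xi\|^2+\|\partial_{\bar v}\xi\|^2}{\|\xi\|^2}.
\]
The kernel of $\eta$ is therefore the kernel of the differential of $z\mapsto(\rho_z,\C\xi_z)$. This map is an immersion on each fiber of $U\to B^\circ$. So the kernel is a complex line field transverse to those fibers. Its integral curves are local sections over $B^\circ$ along which both $\rho_z$ and the line $\C\xi_z\subset\mathsf H_{\rho_z}$ are constant.

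In particular, $Y$ is tangent to the Betti leaves on a nonempty open set. By real analyticity this holds on its whole smooth locus. A leaf that has a germ in $Y$ lies in $Y$, so by density $Y$ is a union of leaves. Finally, $\bar\xi_z$ is tangent to $\Y$ and lies in $H^{1,0}_b$ for all $b$ near $b(z)$. By analytic continuation it lies there for all $b\in\Bt$. \qed

\section{Maps to a constant curve}\label{sect:5}

In this section we turn the spaces $\U_\rho$ into maps of curves, and finish the proof of Theorem \ref{onepar}.

Let $\Y_0$ be the open subset of the smooth locus of $\Y$ on which $\dim\U_\rho$ is positive and locally constant. It is nonempty by Proposition \ref{flat} and semicontinuity. It is invariant under $\pi_1B^\circ$, and it has finite symplectic volume by Remark \ref{finitevol}. The $\U_\rho$ form a smooth vector bundle $\U$ on $\Y_0$.

Put $\widetilde X=X\times_B\Bt$, and regard $\ad\rho$ as a local system on $\widetilde X$. Each $u\in\U_\rho$ is represented by a unique closed holomorphic one-form $\alpha_u$ on $\widetilde X$. Indeed, $\ad\rho$ has no nonzero holomorphic sections on a fiber. So there is a unique closed representative whose restrictions to the fibers have type $(1,0)$. Its $(0,1)$-part is $f\,d\bar b$ for some section $f$. Closedness makes $f$ holomorphic on the fibers, so $f=0$.

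\subsection{A Liouville theorem}
On a compact K\"ahler manifold, the next proposition would follow from the vanishing of exact holomorphic two-forms. Here recurrence takes the place of compactness.

\begin{proposition}\label{commute}
For $\rho\in\Y_0$ and $u,v\in\U_\rho$, we have $[\alpha_u\wedge\alpha_v]=0$ on $\widetilde X$.
\end{proposition}

\begin{proof}
\emph{Step 1: a primitive.} Locally on $\Y_0$, choose a smooth family of flat connections $d_\rho$ on a fixed bundle over $\widetilde X$. Extend $u$ and $v$ to local sections of $\U$. These are complex vector fields on $\Y_0$. The derivative of $d_\rho$ along $u$ is $\alpha_u+d_\rho\phi_u$ for a unique section $\phi_u$. The operator $D_u=u+\ad\phi_u$ and its conjugate $D_{\bar u}$ preserve the types of forms on $\widetilde X$, and they satisfy
\[
[D_u,d_\rho]=\ad\alpha_u,\qquad[D_{\bar u},d_\rho]=\ad\bar\alpha_u .
\]
Applying them to $d_\rho\alpha_v=0$ gives
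\begin{equation}\label{second}
d_\rho(D_u\alpha_v)=-[\alpha_u\wedge\alpha_v],\qquad d_\rho(D_{\bar u}\alpha_v)=-[\bar\alpha_u\wedge\alpha_v].
\end{equation}

So $D_u\alpha_v$ is a holomorphic one-form. Its restrictions to the fibers define a holomorphic map $\Bt\to\mathsf H_\rho$. Both this map and its derivative take values in $H_b^{1,0}$. The derivative is the contraction of $-[\alpha_u\wedge\alpha_v]$ with $\partial/\partial b$. It is orthogonal to every $w\in\U_\rho$, because by \eqref{second}
\[
\pi_*\tr([\alpha_u\wedge\alpha_v]\wedge\bar\alpha_w)=d\,\pi_*\tr(\alpha_u\wedge D_{\bar w}\alpha_v),
\]
and the fiber integral of a $(2,0)$-form is zero.

Let $\beta(u,v)$ be the projection of this map to the $h$-orthogonal complement of $\U_\rho$. It has the same derivative. It is linear over functions in $u$ and $v$, and it is independent of all choices. So we have a canonical holomorphic map
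\[
\beta:\Bt\to\Hom(\U_\rho^{\otimes2},\mathsf H_\rho),
\]
and we must show that $\partial\beta=0$.

The function $f=\log(1+\|\beta\|^2)$ on $\Y_0\times\Bt$ is invariant under $\pi_1B^\circ$. Since $\beta$ and $\partial\beta$ take values in $H_b^{1,0}$, their norms are computed by the constant form $-h$. Hence, along $\Bt$,
\begin{equation}\label{subh}
\partial_b\partial_{\bar b}f\geq\frac{\|\partial_b\beta\|^2}{(1+\|\beta\|^2)^2},\qquad\bigl|\partial_b\|\beta\|\bigr|\leq\|\partial_b\beta\| .
\end{equation}

\emph{Step 2: growth.} Give $\Bt$ and the fibers $X_b$ their hyperbolic metrics. Let $\iota$ be the injectivity radius of $X_b$, and let $\lambda_1>0$ be the least eigenvalue of the Laplacian on sections of $\ad\rho$ over $X_b$. Put
\[
\ell(\rho,b)=\log(1+\lambda_1^{-1})+\log(1+\iota^{-1}).
\]
A unit tangent vector of $\Bt$ has a lift $\zeta$ of type $(1,0)$ for which $\bar\partial\zeta$ is a harmonic Beltrami differential on the fiber. By the Schwarz lemma applied to the Bers embedding, $\|\bar\partial\zeta\|_\infty$ is bounded by an absolute constant. By Ahlfors' formula, so is the rate at which the flow of this lift changes the hyperbolic metric. Hence $\ell$ is Lipschitz in $b$, uniformly in $\rho$.

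Let $u$ be a unit vector. On a fiber, $\bar\partial(\alpha_u(\zeta))$ is the contraction of $\alpha_u$ with $\bar\partial\zeta$. So $\|\alpha_u(\zeta)\|_{L^2}\leq C\lambda_1^{-1/2}$. The mean value inequality gives $\|\alpha_u|_{X_b}\|_\infty\leq C(1+\iota^{-1})$. Contracting $[\alpha_u\wedge\alpha_v]$ with $\zeta$, we conclude that
\begin{equation}\label{growth}
\|\partial\beta\|\leq C\exp(\ell).
\end{equation}

\emph{Step 3: recurrence.} The geodesic flow $w\mapsto w_r$ preserves a finite measure on $(\Y_0\times T^1\Bt)/\pi_1B^\circ$. The function $\ell(w_1)-\ell(w)$ is bounded. By Birkhoff's theorem $\ell(w_r)/r$ converges almost everywhere, and by Poincar\'e recurrence the limit is zero. By \eqref{subh} and \eqref{growth}, we get $f(w_r)=o(r)$ for almost all $w$. We also get $f(w_r)=O(r)$, uniformly over the directions at a given point. By dominated convergence, for almost all $(\rho,b)$ the mean $\bar f(r)$ of $f$ on the circle of radius $r$ about $b$ is $o(r)$.

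Let $\chi=\min(\Delta f,1)\geq0$, where $\Delta$ is the Laplacian of $\Bt$. Green's formula gives
\[
\frac{\bar f(r)-\bar f(0)}r\geq\frac1r\int_0^r\frac1{2\pi\sinh s}\Bigl(\int_{\operatorname{dist}(b,\cdot)\leq s}\chi\Bigr)ds .
\]
The right side lies in $[0,1]$ and tends to $0$ almost everywhere. So its integral over $(\Y_0\times\Bt)/\pi_1B^\circ$ tends to $0$. By invariance of the measure, this integral equals
\[
\Bigl(\frac1r\int_0^r\tanh(s/2)\,ds\Bigr)\int\chi ,
\]
which tends to $\int\chi$. Thus $\chi=0$, and \eqref{subh} gives $\partial\beta=0$.
\end{proof}

\subsection{Factorization}

\begin{proposition}\label{factor}
Let $\rho\in\Y_0$ have dense image in $\SU(2)$. There are a finite \'etale cover $X_1\to\widetilde X$ and a smooth projective curve $X_0$ over $\Qb$, of genus at least $2$, with the following property. For every $b\in\Bt$, the restriction of $\ad\rho$ to $X_{1,b}$ is the pullback of an irreducible unitary local system by a nonconstant map $X_{1,b}\to X_0$.
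\end{proposition}

\begin{proof}
Take $u\neq0$ in $\U_\rho$. On the universal cover of $\widetilde X$, write $\alpha_u=d\Psi$, where $\Psi$ is a holomorphic map to $\mathfrak{sl}_2(\C)=\C^3$. It is equivariant for a homomorphism $\pi_1\Sigma\to\SO(3)\ltimes\C^3$ with linear part $\ad\rho$. Let $\Lambda$ be the image of this homomorphism.

Commuting elements of $\mathfrak{sl}_2$ are proportional. So $d\Psi$ has rank at most one, by Proposition \ref{commute}. Since $u\neq0$, the map $\Psi$ is nonconstant on each fiber. Near any point, choose a coordinate $\Psi_1$ that is nonconstant on the fiber, so that $(\Psi_1,b)$ is a finite map. The symmetric functions of the other coordinates over its sheets depend on $\Psi_1$ alone. Hence $\Psi$ locally takes values in an irreducible germ of a curve.

The irreducible germs of curves in $\C^3$ form a Hausdorff Riemann surface, with charts given by normalizations. The map $\Psi$ lifts to a connected component $S$ of this surface. The group $\Lambda$ acts on $S$ by isometries of the length metric induced from $\C^3$. The image of $S$ spans $\C^3$ affinely, because $\ad\rho$ is irreducible. So the action is faithful.

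Let $\overline\Lambda$ be the closure of $\Lambda$ in the isometry group of $S$. It is locally compact and acts properly. Each of its elements is induced by a unique element of $\SO(3)\ltimes\C^3$, which depends on it continuously. So $\overline\Lambda$ is a Lie group. Its Lie algebra $\mathfrak h\subset\mathfrak{so}_3\ltimes\C^3$ is normalized by $\Lambda$, and consists of vector fields tangent to $S$.

The algebra $\mathfrak h$ contains no nonzero translation, since $S$ is not a line. If $\mathfrak h\neq0$, it therefore projects isomorphically onto $\mathfrak{so}_3$. Its vector fields then have a common zero, and at every other point they span a complex plane. This is impossible for fields tangent to a curve. So $\mathfrak h=0$, and $\Lambda$ acts properly discontinuously on $S$.

By Selberg's lemma, $\Lambda$ has a torsion-free subgroup $\Lambda_1$ of finite index. Let $X_1$ be the corresponding cover, and put $X_0=S/\Lambda_1$. Each $X_{1,b}$ has a nonconstant map to $X_0$, so $X_0$ is compact. The restriction of $\ad\rho$ comes from $\pi_1X_0\to\Lambda_1\to\SO(3)$. This representation has dense image, so $X_0$ has genus at least $2$. Finally, take $b$ above a point of $B^\circ(\Qb)$. By the de Franchis--Severi theorem, $X_{1,b}$ dominates only finitely many curves of genus at least $2$. Hence $X_0$ is defined over $\Qb$.
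\end{proof}

\subsection{Proof of Theorem \ref{onepar}}
A representation in $\mathfrak X$ without dense image has projective image $A_4$, $S_4$ or $A_5$, and there are finitely many of these. Since $d\geq1$, Proposition \ref{factor} applies on a nonempty open subset of $Y(\C)$. Each bundle $V_0$ on $X_b$ in this subset has the following property, for some curve $X_0$ over $\Qb$ of genus at least $2$ and some positive integers $d_1,d_2$:
\begin{itemize}
\item[$(*)$] there are an \'etale cover $X_1\to X_b$ of degree $d_1$, a map $f:X_1\to X_0$ of degree $d_2$, and a stable bundle $W_0$ on $X_0$, such that $\ad V_0|_{X_1}\cong f^*W_0$.
\end{itemize}
There are countably many triples $(X_0,d_1,d_2)$, and for each of them $(*)$ is a constructible condition. So one of these conditions holds at the generic point of $Y$. It then holds for $y$ over an algebraic closure of $\K$.

The cover $X_1$ and the map $f$ are rigid, so they are defined over $\overline K$. For most $p$, we conclude that $W'_p|_{X_1}\cong f^*W_{0,p}$ over $\overline{K}_p$, for some bundle $W_{0,p}$. The absolute Frobenius commutes with $f$, and it pulls $W_p'$ back to $(W,\nabla)$. So, for infinitely many $p$, the reduction of $(W,\nabla)|_{X_1}$ is the pullback by $f$ of a connection on $X_0$. The possible underlying bundles are subsheaves of $f_*(W|_{X_1})$ of rank $3$ and degree $0$, which form a bounded family. Therefore
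\[
(W,\nabla)|_{X_1}\cong f^*(W_1,\nabla_1)
\]
over $\overline K$, for some connection $(W_1,\nabla_1)$ on $X_0\otimes\overline K$.

After extending $K$, we may assume that everything is defined over $K$. The connection $W_1$ has vanishing $p$-curvatures, since its pullback does. By good reduction it extends to a relative connection on all of $X_0\times B$. The traces of its monodromy are holomorphic functions on the compact curve $B(\C)$, so they are constant. Thus the irreducible representation attached to $W|_{X_1}$ is constant up to conjugation. The map $\ad:W\to\End W$ is a split injection, and pullback to $X_1$ is injective on cohomology. It follows that $\kappa=0$, contrary to our assumption. \qed

\section{Proofs of Theorems \ref{main} and \ref{iso}}\label{sect:6}

We will use two known facts about a connection with vanishing $p$-curvatures. It has regular singularities and finite local monodromy \cite[Theorem 13.0]{Ka70}. If its monodromy is virtually solvable, then it is finite \cite{An,Bost,CC}. In rank two, the determinant therefore has finite order, and the monodromy is either finite or has Zariski closure containing $\SL_2$. Note also that a subgroup of $\SL_2$ is Zariski dense exactly when it acts irreducibly on $\Sym^6\C^2$. So Zariski density is a constructible condition in families.

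\begin{proof}[Proof of Theorem \ref{iso}]
By the facts above, the monodromy is semisimple on every fiber. So it suffices to show that its character is locally constant. The character is holomorphic, so we may replace $S$ by any dominant \'etale $S$-scheme. By the Lefschetz theorem we may then assume that the fibers are curves.

We must show that the derivative of the monodromy, a class in $H^1_{\rm dR}(\End V)\otimes\Omega^1_S$, is zero. This can be checked on a finite \'etale cover of $X$. If the generic monodromy is finite, we make the connection trivial. Otherwise we make its determinant trivial, and shrink $S$ so that the monodromy is Zariski dense on every fiber. By Theorem \ref{onepar} the class vanishes along every curve in $S$ defined over $\Qb$. Hence it is zero.
\end{proof}

The next lemma is a special case of a theorem of Andr\'e \cite[\S16]{An}. We recall the short proof.

\begin{lemma}\label{andre}
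Let $A$ be an abelian scheme over a smooth complex variety. An irreducible direct factor $V$ of the Gauss--Manin connection $\mathcal H$ on $H^1_{\rm dR}(A)$ that has vanishing $p$-curvatures has finite monodromy.
\end{lemma}

\begin{proof}
The rational local system of $A$ is semisimple, and the center $L$ of its endomorphism algebra has Hodge type $(0,0)$ \cite[\S4.2]{De}. So $L$ acts on $A$ up to isogeny. Passing to a factor of $A$, we may assume that $L$ is a field. Then $\mathcal H=\bigoplus\mathcal H_\iota$ over the embeddings $\iota$ of $L$, and some $\mathcal H_{\iota_0}$ is a sum of copies of $V$.

Katz's formula \cite[Theorem 3.2]{Ka72} identifies the map that the $p$-curvature induces on the graded pieces of the conjugate filtration with the Frobenius pullback of the Kodaira--Spencer map, up to sign. It is compatible with the action of $L$. So the Kodaira--Spencer map of $\mathcal H_\iota$ vanishes modulo almost every prime at which $\iota^p\equiv\iota_0$. By Chebotarev's theorem, there are infinitely many such primes for each $\iota$. Hence the Hodge filtration of $\mathcal H$ is horizontal. The monodromy then preserves a lattice and a definite Hermitian form, so it is finite.
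\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that the monodromy is infinite. Choose an affine dense open subset $C^\circ\subset C$. Its fundamental group is free, so after a twist by a character of finite order, $V|_{C^\circ}$ is an $\SL_2$-connection. By Selberg's lemma, there is a finite \'etale Galois cover $C_1\to C^\circ$ on which the local monodromies are trivial. Then $V$ extends to the smooth completion $\overline C_1$.

Spread these data out to families $\mathcal C^\circ$, $\mathcal C_1$ and $\overline{\mathcal C}_1$ over a smooth affine $\Qb$-variety $S$, so that $C^\circ$ is the fiber over a complex point. We may assume that the monodromy is Zariski dense on every fiber. In particular $\ad V$ has no nonzero horizontal sections on the fibers of $\overline{\mathcal C}_1$, and the same holds modulo large primes.

By Theorem \ref{iso}, the obstruction class of Section \ref{sect:kappa} vanishes. So $\nabla$ has a unique extension to an absolute $\SL_2$-connection on $\overline{\mathcal C}_1$ with curvature in $\ad V\otimes\Omega^2_S$. By the Bianchi identity this curvature is horizontal along the fibers, so it is zero. The $p$-curvature of the extension vanishes in the vertical direction, and its values on vector fields of $S$ are horizontal sections of $\ad V$. So it also vanishes for large $p$. By uniqueness, the extension descends from $\mathcal C_1$ to $\mathcal C^\circ$.

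We have obtained a Zariski dense representation of $\pi_1(\mathcal C^\circ(\C))$ in $\SL_2(\C)$ that is quasi-unipotent at infinity. By Corlette--Simpson \cite[Theorem 2]{CS}, there are two possibilities. The first is that it is the pullback of a tautological representation of a polydisk Shimura stack. It is then a direct factor of the $H^1$ of an abelian scheme, which Lemma \ref{andre} excludes. The second is that it factors projectively through a surjection onto a hyperbolic orbicurve $O^\circ$, possibly with punctures. A variety has only finitely many such surjections \cite[Proposition 2.8]{CS}. Since $\mathcal C^\circ$ is defined over $\Qb$, so is $O^\circ$.

The restriction $C^\circ\to O^\circ$ is nonconstant, because the projective monodromy of $C^\circ$ is infinite. Hence the projective representation on $O^\circ$ has finite local monodromy. Let $O$ be the completion of the underlying curve, and weight each point by the order of the local monodromy there. Then $O$ is defined over $\Qb$. The map $C\to O$ is a morphism, since $V$ has no local monodromy at points of $C$, and the projective monodromy factors through it. The orbicurve $O$ is hyperbolic by Zariski density.

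Finally, suppose that $O$ is triangular. Lift the representation to $\SL_2(\C)$ on $\bP^1$ minus three points. The resulting hypergeometric connection agrees with $V$ on a common generically finite cover, so it has vanishing $p$-curvatures. By Katz \cite[\S6]{Ka72} its monodromy is finite, a contradiction.
\end{proof}

\section{Curves without maps to constant orbicurves}\label{sect:7}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $C=\overline C\setminus\Pi$, where $\Pi$ consists of $n$ points, and suppose that the conjecture fails in rank $2$ on $C$. Take $f:\overline C\to O$ from Theorem \ref{main}. Let $P_0\subset O$ be the set of points of weight greater than $1$. Let $P_1$ be the set of the remaining branch points and images of punctures. The $\Q$-divisor $K_{\overline C}+\Pi-f^*K_O^{\rm orb}$ given by the Riemann--Hurwitz formula is effective, and it has degree at least $1$ over each point of $P_1$. Hence
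\begin{equation}\label{RH}
|P_1|+\deg f\cdot\deg K_O^{\rm orb}\leq2g-2+n .
\end{equation}
The pair $(O,P_0)$ is defined over $\Qb$, and $C$ is defined over a finite extension of the field generated by the points of $P_1$. So the moduli of $C$ have transcendence degree at most $|P_1|\leq2g-3+n$. This proves (1).

Since $\deg K_O^{\rm orb}\geq1/42$, inequality \eqref{RH} bounds the degree of $f$, the genus of $O$, and the sizes of $P_0$ and $P_1$ in terms of $g$ and $n$. So the data $(C,f,O,P_0,P_1)$ belong to one of finitely many Hurwitz spaces $\mathcal H$, which are defined over $\Qb$. The map $\mathcal H\to M_{g,n}$ has finite fibers, by \cite[Proposition 2.8]{CS}. By the Riemann existence theorem, each component of $\mathcal H$ dominates the moduli space of pairs $(O,P_0)$. That space has positive dimension, because $O$ is hyperbolic and not triangular.

The fibers of $\mathcal H$ over that space therefore map to an algebraic family of subvarieties of $M_{g,n}$ of positive codimension. Their degrees are bounded in terms of $g$, $n$ and the embedding. The moduli point of $C$ lies on the member attached to $(O,P_0)$, which is defined over $\Qb$. This proves (2).
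\end{proof}

\end{document}
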